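\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\bU}{\mathbf U}
\newcommand{\bT}{\mathbf T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\sG}{\mathscr G}
\newcommand{\ov}{\overline}
\newcommand{\bigO}{\mathsf O}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
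\renewcommand{\theconjecture}{\Alph{conjecture}}

\title[Reductions of crystabelline representations of arbitrary slope]{On the reductions of two-dimensional crystabelline representations of arbitrary slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We give a closed formula for the semi-simplified reduction modulo $p$ of the crystabelline representation $V_{k,a,\varepsilon}$, for every weight $k$, every character $\varepsilon$ of conductor at least $p^2$, and every eigenvalue $a$. The formula includes the unramified characters and needs no genericity hypothesis. It shows that the conjecture of Buzzard and Gee on the integrality of slopes holds precisely when $\varepsilon(-1)=(-1)^k$, and it lists all the counterexamples otherwise. The proof also applies to trianguline representations near the boundary of weight space.
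\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime. Consider an integer $k\geqslant2$, a finite order character $\varepsilon:\ZZ_p^\times\to\ov\QQ_p^\times$ of conductor at least $p^2$, and an element $a\in\ov\QQ_p$ with $0<v_p(a)<k-1$. These data determine an irreducible two-dimensional crystabelline representation $V_{k,a,\varepsilon}$ of $G_{\QQ_p}$ (see section~\ref{secCrys}). We write $\ov V_{k,a,\varepsilon}$ for its semi-simplified reduction. Put
\[
\delta(z)=z^{k-2}\varepsilon(z),\qquad T=\delta(1+p)-1,\qquad v_T=v_p/v_p(T),
\]
and choose $\kappa\in\ZZ$ such that $\delta$ reduces to $z\mapsto z^\kappa$. We call $v_T(a)$ the slope. The following is conjecture~4.2.1 in~\cite{BG16}.

\begin{conjecture}[Buzzard--Gee]\label{CONJ}
The reduction $\ov V_{k,a,\varepsilon}$ can be reducible only if the slope is an integer.
\end{conjecture}

\subsection{The main theorem}\label{subMain}
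Write $v_T(a)=m(p-1)+r$ with $m\in\ZZ_{\geqslant0}$ and $0\leqslant r<p-1$. Let $c\in\{1,\dots,p-1\}$ be congruent to $\kappa-2m$ modulo $p-1$. Let $c^*=c$ if $r\leqslant c$, and $c^*=c+p-1$ if $r>c$. Define
\[
b=\frac{a}{(-T^{p-1})^m},\qquad j=\lfloor\min\{r,c^*-r\}\rfloor,\qquad l=c^*-j.
\]
Then $v_T(b)=r$ and $0\leqslant j\leqslant r\leqslant l\leqslant p-1$. If $l=j+1$, define also
\[
\phi=(-1)^l\Big(\frac{l!\,b}{T^l}-\frac{T^j}{j!\,b}\Big).
\]
As usual, $\omega$ is the modulo $p$ cyclotomic character, $\mu_\lambda$ is the unramified character with value $\lambda$ at geometric Frobenius, and $\ind(\omega_2^{i})$ is normalized to have determinant $\omega^i$.

\begin{theorem}\label{MAIN}
The reduction $\ov V=\ov V_{k,a,\varepsilon}$ is given as follows.
\begin{enumerate}
\item Suppose that $l=j+1$ and $v_T(\phi)\geqslant0$. Then
\[
\ov V\cong\mu_\lambda\omega^{l+m}\oplus\mu_{\lambda^{-1}}\omega^{l+m},\qquad\text{where }\lambda+\lambda^{-1}=\ov\phi.
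\]
\item In all other cases, let $\lambda\in\ov\FF_p$ be the reduction of
\[
(-1)^j\left(j!\binom{l+1}{j}\frac{b}{T^j}-\frac1{l!}\binom{l}{j-1}\frac{T^l}{b}\right),
\]
where $\binom l{-1}=0$. Then
\[
\ov V\cong\begin{cases}\mu_\lambda\omega^{l+1+m}\oplus\mu_{\lambda^{-1}}\omega^{j+m}&\text{if }\lambda\ne0,\\ \ind(\omega_2^{l-j+1})\otimes\omega^{j+m}&\text{if }\lambda=0.\end{cases}
\]
\end{enumerate}
\end{theorem}

The two terms of $\phi$ have valuations $r-l$ and $j-r$. So case~(1) forces $r=j+\frac12$, and it consists of two closed disks at that slope. It also forces $\kappa$ to be odd. Conversely, if $\kappa$ is odd then it occurs at the slope $c/2$ with $m=0$. This gives the following.

\begin{corollary}\label{COR}
The representation $\ov V_{k,a,\varepsilon}$ is reducible exactly in case~(1) and in the case where the slope is an integer and neither of the following holds:
\[
r=c;\qquad\qquad 2r=c^*\ \text{ and }\ v_T\big((r+1)!\,(r-1)!\,b^2-T^{2r}\big)>2r.
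\]
In particular, conjecture~\ref{CONJ} is true for the pair $(k,\varepsilon)$ if and only if $\varepsilon(-1)=(-1)^k$.
\end{corollary}

Theorem~\ref{MAIN} strengthens the main theorem of Arsovski~\cite{Ars17}. That theorem concerns non-integer slopes below $\frac{p-1}2$. It finds the disks of case~(1) in that range, and confines $\ov V$ to a list of at most $\nu=\lceil v_T(a)\rceil$ representations. Our value of $\lambda+\lambda^{-1}$ agrees with the one there. The twist printed there as $\omega^{2\nu-1}$ should be $\omega^\nu$, as the determinant shows. It is suggested in~\cite{Ars17} that every member of the list occurs, but by theorem~\ref{MAIN} only one irreducible member does.

\subsection{Relation to modular forms and to earlier work}
Consider a newform of level $Np^n$, with $p\nmid N$ and $n\geqslant2$, whose character has $p$-part $\varepsilon$ of conductor $p^n$. Its Galois representation at $p$ is an unramified twist of some $V_{k,a,\varepsilon}$. Through this relation, the ghost theorem of Liu, Truong, Xiao, and Zhao~\cite{LTXZ} determines the slopes at which a given reducible reduction occurs, provided that $p\geqslant11$ and the reduction is very generic. Wang~\cite{Wan26} studies the ghost theorem in the non-generic case, and An~\cite{An26} uses the slopes from~\cite{LTXZ} to count the components of the corresponding deformation rings. Theorem~\ref{MAIN} also identifies the irreducible reductions and the unramified characters, and it holds for all odd $p$ and all residual representations. Its extension to trianguline representations (theorem~\ref{TRI}) has the following consequence, which is in~\cite{LTXZ} under the hypotheses above.

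\begin{corollary}\label{EIGEN}
Consider the points of the eigencurve of any tame level whose weight $\delta$ satisfies $0<v_p(T)<1$ and whose residual representation is reducible at $p$. At such a point $v_p(a_p)/v_p(T)$ lies in $\frac12\ZZ$, and it lies in $\ZZ$ if $\delta(-1)=1$. This ratio is constant on each connected component of the locus of these points.
\end{corollary}

As in~\cite{BG09,BG13,Ars17}, we compute on the $\GL_2(\QQ_p)$ side and apply Berger's theorem. Our lattices come from the estimate of Liu, Wan, and Xiao~\cite{LWX17} for the Mahler basis. A twisted periodicity of slopes appears in~\cite{LWX17} and in work of Bergdall and Pollack~\cite{BP16}. We obtain such a periodicity for the lattices themselves by differentiating. The main difference from~\cite{Ars17} is that we do not eliminate possible factors of the reduction. We use a Bockstein argument to show that one particular factor survives, and one factor determines $\ov V$. We do not use the ghost theorem or the results of~\cite{Ars17}. The prime $2$ and characters of conductor dividing $p$ are not treated.

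\section{Crystabelline and trianguline representations}\label{secCrys}

More generally, let $\delta:\ZZ_p^\times\to\ov\QQ_p^\times$ be any continuous character such that $T=\delta(1+p)-1$ satisfies $0<v_p(T)<1$. Extend it by $\delta(p)=1$, and let $\chi(z)=z|z|$. Let $a\neq0$ have positive valuation. If $\delta=z^{k-2}\varepsilon$ with $k\geqslant2$ and $\varepsilon$ of finite order, we require that $v_p(a)<k-1$. By~\cite{Col08}, the non-split extension of $(\varphi,\Gamma)$-modules over the Robba ring
\[
0\to\mathscr R(\mu_a\delta\chi)\to D\to\mathscr R(\mu_{a^{-1}})\to0
\]
corresponds to an irreducible representation $V_{\delta,a}$. For $\delta=z^{k-2}\varepsilon$ this is $V_{k,a,\varepsilon}$, in the normalization of~\cite{Ars17}, and then $v_p(T)\leqslant\frac1{p-1}\leqslant\frac12$. The definitions of subsection~\ref{subMain} make sense for $(\delta,a)$, so theorem~\ref{MAIN} is a special case of the following.

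\begin{theorem}\label{TRI}
If $v_p(T)\leqslant\frac12$, then theorem~\ref{MAIN} holds for $\ov V_{\delta,a}$. If $\frac12<v_p(T)<1$, then it holds except possibly when $l=j+1$ and $v_T(\phi)>-\frac12$.
\end{theorem}

The excluded values of $a$ form two open disks at each slope where case~(1) occurs. We do not compute the reduction on them.

\begin{proof}[Proof that theorem~\ref{TRI} implies corollary~\ref{EIGEN}]
We may assume that $v_p(a_p)>0$. If $\delta$ is not locally algebraic, then the representation at $p$ is an unramified twist of some $V_{\delta,a}$ with $v_p(a)=v_p(a_p)$, by~\cite{Kis03} and~\cite{Col08}. Theorem~\ref{TRI} gives the first claim at such points. They are $p$-adically dense, and both the ratio and the residual representation are locally constant, so the claim holds everywhere. An affinoid in our locus is then the disjoint union of finitely many affinoid subdomains $|a_p^2|=|T^i|$, which gives the last claim.
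\end{proof}

\section{The local Langlands correspondence}

Let $E/\QQ_p$ be a large finite extension, with ring of integers $\OO$, uniformizer $\varpi$, and residue field $\FF$. Let $G=\GL_2(\QQ_p)$, $K=\GL_2(\ZZ_p)$, and $Z=p^\ZZ$. Let $I\subset K$ be the upper triangular Iwahori subgroup. The group $Z$ acts trivially on all our representations. We write $\ind_H^GW=\OO[G]\otimes_{\OO[H]}W$ and $[h,w]=h\otimes w$, and we abbreviate $\ind_{KZ}^G$ to $\ind$. For a statement $P$, the symbol $[P]$ is $1$ if $P$ holds and $0$ otherwise. Put
\[
\Pi=\mat01p0,\qquad g_\infty=\mat{-1}001,\qquad g_t=\mat t110,\qquad U=\sum_{t=0}^{p-1}g_t\Pi=\sum_{t=0}^{p-1}\mat pt01.
\]

\subsection{The principal series representation}
Let $\eta=\delta\mu_{a^2}$. Let $\mathcal P$ be the space of locally analytic functions $F$ on the non-zero row vectors in $\QQ_p^2$ such that $F(zv)=\eta(z)F(v)$, with the action $(hF)(v)=a^{-v_p(\det h)}F(vh)$. This is the locally analytic principal series $\Ind(\mu_{a^{-1}}\otimes\mu_a\delta)$. Its universal unitary completion is the Banach representation $B(V_{\delta,a})$ of the $p$-adic local Langlands correspondence (\cite{BB10,Col10}; see also section~6 of~\cite{Eme06}).

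\subsection{A presentation by compact induction}
Let $h=\mat{h_1}{h_2}{h_3}{h_4}\in G$ have entries in $\ZZ_p$, with $p\nmid h_1$ and $p\mid h_3$. It acts on functions on $\ZZ_p$ by
\[
(h*\varphi)(z)=\delta(h_1+h_3z)\,\varphi\Big(\frac{h_2+h_4z}{h_1+h_3z}\Big).
\]
Write $h*\binom zn=\sum_iP_{i,n}(h)\binom zi$. For fixed $\kappa$, the coefficient $P_{i,n}(h)$ is the value at $T$ of an element of $\ZZ_p[[T]]$ that does not depend on $\delta$. Proposition~3.14 in~\cite{LWX17} says that
\begin{equation}\label{eqHalo}
P_{i,n}(h)\in(p,T)^{\max\{i-n,0\}},\qquad P_{i,n}(h)\in(p,T)^{\max\{i-\lfloor n/p\rfloor,0\}}\ \text{ if }p\mid h_4.
\end{equation}
Define
\[
e_n=T^n\tbinom zn,\qquad f_n=T^{\lfloor n/p\rfloor}\tbinom zn,\qquad s(n)=n-\lfloor n/p\rfloor,
\]
so that $e_n=T^{s(n)}f_n$. By~\eqref{eqHalo}, the modules of functions $L=\prod_{n\geqslant0}\OO e_n$ and $L_0=\prod_{n\geqslant0}\OO f_n$ are stable under $I$. Moreover, the Hecke operator
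\[
\bU[h,\varphi]=\sum_{t=0}^{p-1}\big[h\mat pt01,\varphi(pz-t)\big]
\]
maps $\ind_{IZ}^GL_0$ to $\ind_{IZ}^GL$. So there is a $G$-equivariant map
\[
d=\bU-a:\ X_1=\ind_{IZ}^G(L_0\cap a^{-1}L)\longrightarrow X_0=\ind_{IZ}^GL.
\]
Let $\Theta$ be the cokernel of $d$ modulo its $\OO$-torsion, and let $\ov\Theta=\Theta/\varpi\Theta$.

\begin{lemma}\label{LEMlattice}
The representation $\ov\Theta$ is the reduction of an open bounded $G$-stable lattice in $B(V_{\delta,a})$.
\end{lemma}

\begin{proof}
Let $F_\varphi(v_1,v_2)$ equal $\eta(v_1)\varphi(v_2/v_1)$ if $v_2/v_1\in\ZZ_p$, and $0$ otherwise. The assignment $[h,\varphi]\mapsto hF_\varphi$ identifies $X_0[1/p]=X_1[1/p]$ with a direct sum of spaces of functions, one supported on each disk of $\mathbb P^1(\QQ_p)$. The operator $a^{-1}\bU$ cuts a function into its restrictions to the $p$ maximal subdisks. Hence every element is congruent modulo the image of $d$ to one supported on pairwise disjoint disks, and $\Theta$ embeds in $\mathcal P$.

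By Amice's theorem, $L$ is a bounded set of functions that are analytic on all disks of some fixed radius. It also contains $\OO[[pz]]$. So $\Theta$ is an open lattice in $\mathcal P$ generated over $\OO[G]$ by a bounded set, and such a lattice defines the universal unitary completion.
\end{proof}

\subsection{The modulo $p$ correspondence}\label{subModp}
A \emph{factor} means an irreducible subquotient over $\ov\FF_p$. Let $\sigma=\sigma_t(i)=\Sym^t\otimes\det^i$ with $0\leqslant t\leqslant p-1$. Let $\bT$ be the usual Hecke operator on $\ind\sigma$. If $\xi\in\sigma$ is an eigenvector for $I$, then
\[
\bT\xi=U\xi+[t=0]\,g_\infty\Pi\xi.
\]
Put $\pi(t,\lambda,\omega^i)=\ind\sigma/(\bT-\lambda)$. We use the following facts from~\cite{BL94,Bre03}.
\begin{itemize}
\item The representation $\ind\sigma$ is free over its endomorphism ring $\ov\FF_p[\bT]$. An endomorphism that carries $\sigma$ from the base vertex of the tree to the neighboring vertices is a scalar multiple of $\bT$.
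\item Every factor of $\ind\sigma$ is a factor of some $\pi(t,\lambda,\omega^i)$. If $\ind\sigma$ and $\ind\sigma'$ have a common factor, then the highest weights of $\sigma$ and $\sigma'$ are equal or conjugate as characters of $(\FF_p^\times)^2$.
\item The representation $\pi(t,0,\omega^i)\cong\pi(p-1-t,0,\omega^{i+t})$ is irreducible. For fixed $i$ and $0<t<p-1$, the $\pi(t,\lambda,\omega^i)$ are irreducible and pairwise non-isomorphic.
\end{itemize}
By lemma~\ref{LEMlattice}, the main theorem of~\cite{Ber10} takes the following form. Here $\pi(t,\lambda,\psi)$ is the twist of $\pi(t,\lambda,1)$ by the character $\psi$, and $t'\in\{0,\dots,p-2\}$ is congruent to $p-3-t$ modulo $p-1$.

\begin{theorem}[Berger]\label{BERGER}
If $\ov V_{\delta,a}\cong\ind(\omega_2^{t+1})\otimes\psi$, then $\ov\Theta\cong\pi(t,0,\psi)$. If $\ov V_{\delta,a}\cong(\mu_\lambda\omega^{t+1}\oplus\mu_{\lambda^{-1}})\otimes\psi$, then $\ov\Theta$ has the same semi-simplification as $\pi(t,\lambda,\psi)\oplus\pi(t',\lambda^{-1},\omega^{t+1}\psi)$.
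\end{theorem}

\subsection{Reformulation of theorem~\ref{TRI}}
By the classification in~\cite{BL94,Bre03}, non-isomorphic semi-simple Galois representations correspond to disjoint sets of factors. So it is enough to prove the following.

\begin{theorem}\label{REFORM}
Under the hypotheses of theorem~\ref{TRI}, the representation $\ov\Theta$ has a factor in common with $\pi(p-2,\lambda,\omega^{l+m})$ in case~(1), and with $\pi(l-j,\lambda,\omega^{j+m})$ in case~(2).
\end{theorem}

Until section~\ref{secAnnulus} we assume that $v_p(T)\leqslant\frac12$, that is, $p\in T^2\OO$.

\section{Notation}\label{secNot}

The set $\sG=\{g_0,\dots,g_{p-1},g_\infty\}$ represents $K/I$. For $g\in\sG$, let $v'_g$ and $v_g$ be the first and second rows of $g^{-1}$. Thus $(v_g,v_g')$ is $((1,-t),(0,1))$ for $g=g_t$, and $((0,1),(-1,0))$ for $g=g_\infty$. With $v\wedge w=v_1w_2-v_2w_1$, we have $v_g\wedge v_g'=1$. The $K$-modules
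\[
\cS=\bigoplus_{g\in\sG}[g,L_0],\qquad\cT=\bigoplus_{g\in\sG}[g\Pi,L]
\]
satisfy $\ind\cS=\ind_{IZ}^GL_0$ and $\ind\cT=X_0$. We write $x_g$ for the $g$-component of an element $x$ of either. The operator $\bU$ is induced from a map $\cS\to\cT$. If $F=\sum_ggF_{x_g}$ is the function attached to $x\in\cS$, then
\begin{equation}\label{eqU}
(\bU x)_g(z)=F(v_g+pzv'_g).
\end{equation}

If $P\in(p,T)^i$, then $P(T)/T^i$ is congruent modulo $T$ to the coefficient of $T^i$ in $P$, because $p/T\in T\OO$. So, by~\eqref{eqHalo}, the modules $\cS/T$ and $\cT/T$ with their bases and $K$-actions, and the map $\bU$ between them, come from objects
\[
Q:\ov\cS\longrightarrow\ov\cT
\]
that are \emph{defined over $\FF_p$ and depend only on $\kappa$}. We extend their scalars without comment.

Let $A_N\subset\ov\cS$ be the span of the $[g,f_n]$ with $n<N$. Let $B^N\subset\ov\cT$ consist of the elements that involve only the $[g\Pi,e_n]$ with $n\geqslant N$. By~\eqref{eqHalo}, $B^N$ is stable under $K$, and so is $A_N$ if $p\nmid N$. Lemma~\ref{LEMperiod} below shows that every $A_N$ is stable. Let $A_\infty=\bigcup A_N$.

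Put $M=mp$, so that $s(M+n)=m(p-1)+n$ for $0\leqslant n\leqslant p-1$, while $s(M-1)=s(M)$ and $s(M+p)=s(M+p-1)$. Let $\chi_n$ be the character $h\mapsto h_1^{c-n+m}h_4^{n+m}$ of $I$, and let $\cI_n=\ind_{IZ}^G\chi_n$. The quotients
\[
A_{M+n+1}/A_{M+n}\cong\ind_I^K\chi_n,\qquad B^{M+n}/B^{M+n+1}\cong\ind_I^K\chi_{c-n}
\]
have the same two factors, and both induce to $\cI_n$. We say that their factors, and the factors of $\cI_n$, have \emph{type $n$}. We call $n$ and $n'$ \emph{linked} if $n'\equiv n$ or $n'\equiv c-n$ modulo $p-1$. By subsection~\ref{subModp}, the type of a factor is well defined up to linkage.

For $0\leqslant\nu\leqslant p$, let $N_\nu$ and $C_\nu$ be the kernel and cokernel of $Q:A_{M+\nu}\to\ov\cT/B^{M+\nu}$. They have the same factors, with multiplicities. For $0\leqslant n\leqslant p-1$, let $Y_n=A_{M+n+1}\cap Q^{-1}B^{M+n}$. An element $x\in Y_n$ has leading coefficients $\alpha$ and $\beta$, defined by
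\[
x_g=n!\,\alpha(v_g)f_{M+n}+(\text{lower terms}),\qquad (Qx)_g=\beta(v_g)e_{M+n}+(\text{higher terms}).
\]
There are exact sequences
\begin{equation}\label{eqExact}
\begin{gathered}
0\to N_n\to Y_n\xrightarrow{\ \alpha\ }A_{M+n+1}/A_{M+n}\xrightarrow{\ Q\ }C_n,\\
0\to N_{n+1}\to Y_n\xrightarrow{\ \beta\ }B^{M+n}/B^{M+n+1}\to C_{n+1}.
\end{gathered}
\end{equation}
The two maps on the right have the same cokernel, namely $\ov\cT/(QA_{M+n+1}+B^{M+n})$.

\section{Periodicity in the slope}

The element $a$ plays no role in this section and the next, so $m\geqslant0$ may be arbitrary.

\begin{lemma}\label{LEMblock}
The space $A_p$ is stable under $K$. It is the representation on functions $x(w,v)$ of two independent vectors in $\FF_p^2$ that are homogeneous of degree $0$ in $w$ and of degree $\kappa$ in $v$. In these terms $x_g$ is the polynomial of degree less than $p$ with $x_g(z)=x(v_g,v_g'+zv_g)$, and
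\begin{equation}\label{eqQ}
(Qx)_g=\sum_{i\geqslant0}\Big(\sum_{t\in\FF_p}t^i\,x(v'_g-tv_g,v_g)\Big)e_i.
\end{equation}
In particular, $Q:A_p\to\ov\cT/B^p$ is bijective.
\end{lemma}

\begin{proof}
Since everything depends only on $\kappa$, we may take $\delta$ of finite order and conductor $p^2$. The $n$th Mahler coefficient of an $\OO$-valued function of period $p$ is divisible by $p^{\lfloor n/p\rfloor}$. So these functions form an $I$-stable submodule of $L_0$, whose image modulo $T$ is the span of $f_0,\dots,f_{p-1}$. For such a function $\varphi$, we record the reduction of $F=gF_\varphi$ as $x(w,\cdot)$, where $w=v_g$. The function $F$ vanishes on the residue disk of $w$. On any other residue disk,
\[
F(v+pzv')=F(v)\,\delta(1+ptz)=F(v)(1+T)^{tz},\qquad t=\frac{w\wedge v'}{w\wedge v}.
\]
Here $w$ is proportional to $v'-tv$, and $(1+T)^{tz}\equiv\sum_it^ie_i$ modulo $TL$. So~\eqref{eqU} gives~\eqref{eqQ}. The last claim follows from the invertibility of the Vandermonde matrix.
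\end{proof}

Let a prime denote the objects attached to $\kappa-2m$ in place of $\kappa$. Define $\theta_0:A_\infty\to A'_\infty$ and $\theta:\ov\cT\to\ov\cT{}'$ on each component as the $m$th powers of
\[
f_n\mapsto f_{n-p}-f_{n-p^2}\qquad\text{and}\qquad e_n\mapsto e_{n-p}-e_{n-1},
\]
where terms of negative index are zero.

\begin{lemma}\label{LEMperiod}
The maps $\theta_0$ and $\theta$ are $K$-equivariant once their targets are twisted by $\det^m$, and $\theta Q=Q'\theta_0$. They are surjective, with kernels $A_M$ and $QA_M$. The map $Q$ is injective on $A_M$, and $\ov\cT=QA_M\oplus B^M$.
\end{lemma}

\begin{proof}
It is enough to prove the first sentence for $m=1$. Take $\delta$ of finite order and conductor $p^2$, and let $\delta'=z^{-2}\delta$. Then $T'/T\equiv1$ and $T^{p-1}/p\equiv-1$ modulo $T$. As $\delta$ is locally constant,
\[
\tfrac d{dz}(h*_\delta\varphi)=\det(h)\;h*_{\delta'}\tfrac{d\varphi}{dz}.
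\]
Each non-zero block of $\bU:\cS\to\cT$ is the action of a matrix $p(\tilde g\Pi)^{-1}g$ with $g,\tilde g\in\sG$, which has determinant $-p$. So the operators $\frac pT\frac d{dz}$ on $L_0$ and $-\frac1T\frac d{dz}$ on $L$ are equivariant up to $\det$, and they intertwine $\bU$ and $\bU'$. From $\frac d{dz}\binom zn=\sum_{i\geqslant1}\frac{(-1)^{i-1}}i\binom z{n-i}$ we get
\begin{align*}
-\tfrac1T\tfrac d{dz}e_n&=\textstyle\sum_{i\geqslant1}(-1)^i\frac{T^{i-1}}ie_{n-i}\equiv e_{n-p}-e_{n-1}\pmod T,\\
\tfrac pT\tfrac d{dz}f_n&\equiv\textstyle\sum_{i\geqslant1}(-1)^{i-1}\frac{T^{i-1}}if_{n-pi}\equiv f_{n-p}-f_{n-p^2}\pmod T.
\end{align*}
In the second line, the omitted terms $f_{n-i}$ with $p\nmid i$ have coefficients divisible by $p/T$. This proves the first sentence.

By triangularity, $\theta_0$ is surjective with kernel $A_M$, and $\theta$ maps $B^M$ bijectively to $\ov\cT{}'$. It remains to see that $Q:\ker\theta_0\to\ker\theta$ is bijective. For $m=1$ this is lemma~\ref{LEMblock}, and the general case follows by induction.
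\end{proof}

Consequently $\theta_0$ identifies $A_\infty\cap Q^{-1}B^M$ with $A'_\infty$. This lowers indices by $M$. It preserves the highest coefficient of each $x_g$ (in indices at least $M$) and the two lowest coefficients of each $(Qx)_g$. So $N_\nu$, $C_\nu$, $Y_n$, $\alpha$, and $\beta$ are the twists by $\det^m$ of the same objects for $m=0$ and $\kappa=c$.

If $m\geqslant1$, then $\theta e_{M-1}$ involves only indices congruent to $-1$ modulo $p-1$, so it does not involve $e_0$. Therefore
\begin{equation}\label{eqStray}
[\Pi,e_{M-1}]=Qy'+z',\quad\text{with } y'\in A_M,\ z'\in B^{M+1},\ \text{and } z'_g=0\text{ for }g\ne g_\infty.
\end{equation}

\section{Combinatorial identities}

In this section $j$ and $l$ are any elements of $\{0,\dots,p-1\}$ with $j+l\equiv c$ modulo $p-1$. We call $(j,l)$ a \emph{pair} if moreover $j\leqslant l$. In each proof we assume that $m=0$, as lemma~\ref{LEMperiod} allows, and we use the model of lemma~\ref{LEMblock}.

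\begin{lemma}\label{LEMxR}
To each polynomial $R(w,v)$ of bidegree $(p-1-l,j)$ is attached, linearly, an element $x_R\in A_{M+j+1}\cap Q^{-1}B^{M+l}$ with the following properties. Let $g\in\sG$ and $(v,v')=(v_g,v'_g)$.
\begin{enumerate}
\item The coefficient of $f_{M+j}$ in $(x_R)_g$ is $j!R(v,v)$, and that of $e_{M+l}$ in $(Qx_R)_g$ is $-R(v,v)$.
\item Suppose that $R(v,v)=0$, $j\geqslant1$, and $l\leqslant p-2$. Then the coefficient of $f_{M+j-1}$ is $(j-1)!R_2$, and that of $e_{M+l+1}$ is $R_1$. Here $R_i$ is the derivative of $R$ at $(v,v)$ in the $i$th variable, in the direction $v'$.
\item If $(Qx_R)_g$ has no terms of index below $M+p-1$, then its coefficient of $e_{M+p}$ is zero.
\item If $j<l$, then the space of all $x_R$ contains a subrepresentation $\tau_{j,l}\cong\sigma_{p-1-l+j}(l+m)$ on which $x_R\mapsto(R(v_g,v_g))_{g\in\sG}$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
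Take $x_R(w,v)=(w\wedge v)^lR(w,v)$. Then
\begin{align*}
x_R(v,v'+zv)&=R(v,v'+zv)=R(v,v)z^j+R_2z^{j-1}+\cdots,\\
x_R(v'-tv,v)&=R(tv-v',v)=R(v,v)t^{p-1-l}-R_1t^{p-2-l}+\cdots.
\end{align*}
The sum $\sum_tt^i$ is $0$ for $0\leqslant i<p-1$ and is $-1$ for $i=p-1$. This gives (1) and (2). Part (3) holds because $e_p$ and $e_1$ have the same coefficient in~\eqref{eqQ}. For (4), restriction of polynomials to the diagonal has an equivariant section, since the total degree is less than $p$.
\end{proof}

For a pair $(j,l)$, put $(\cF\alpha)(v)=\sum_{g\in\sG}(v_g\wedge v)^{l-j}\alpha(v_g)$, with the convention $0^0=1$.

\begin{lemma}\label{LEMrel}
Let $(j,l)$ be a pair.
\begin{enumerate}
\item If $l\leqslant p-2$ or $j=0$, then $\alpha$ is surjective on $Y_j$, the kernel of $\cF$ has dimension $p-l+j$, and on $Y_j$ we have
\[
\beta=\tbinom{l+1}j^{-1}\cF\alpha-[j=l]\,\alpha.
\]
\item If $1\leqslant j<l$, then $\beta$ is surjective on $Y_l$, and on $Y_l$ we have $\alpha=-\binom l{j-1}^{-1}\cF\beta$.
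\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given forms $P_g$ of degree $j$, define $x\in A_{j+1}$ by $x(v_g,v)=(v_g\wedge v)^lP_g(v)$. Its leading coefficients are $\alpha(v_g)=P_g(v_g)$. The $l$th powers of linear forms span the forms of degree $l$. So, for any form $S$ of degree $l-j$, we can choose the $P_g$ such that
\begin{equation}\label{eqS}
\sum_g(v_g\wedge w)^lP_g(v)=(v\wedge w)^jS(w).
\end{equation}
Fix $g$, and substitute $v=v_g$ and $w=v_g+zv'_g$. If $\gamma_i$ is the coefficient of $e_i$ in $(Qx)_g$, we get
\[
\sum_i\tbinom li\gamma_iz^i+\alpha(v_g)z^l=z^jS(v_g+zv_g').
\]
Hence $x\in Y_j$ and $\binom lj\beta+[j=l]\alpha=S$.

Now let $\Omega=\partial_{v_1}\partial_{w_2}-\partial_{v_2}\partial_{w_1}$ be Cayley's operator. It satisfies
\[
\Omega\big((v\wedge w)^iS(w)\big)=i(i+1+l-j)(v\wedge w)^{i-1}S(w).
\]
Applying $j!^{-2}\Omega^j$ to~\eqref{eqS} gives $\binom lj\cF\alpha=\binom{l+1}jS$. Both binomial coefficients are units, so the formula for $\beta$ holds for our elements $x$.

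As $S$ varies, $\cF\alpha$ runs through all forms of degree $l-j$. So $\ker\cF$ has dimension $p-l+j$. A form of degree $p-1$ sums to zero over the $v_g$. Thus each $x_R$ is one of our elements, with $S=0$, and the leading coefficients of the $x_R$ fill $\ker\cF$. So $\alpha$ is already surjective on our elements. Finally, no index in $[0,j)$ is linked to $j$. Hence $\ker\alpha\subset A_j$ has no factor of type $j$, and $\beta$ vanishes on it. The formula therefore holds on all of $Y_j$.

(2) Let $x^\vee(w,v)=(w\wedge v)^{-c}x(v,w)$. Up to a twist, this is an isomorphism from the space $A_p$ for $c$ to the space $A_p$ for $-c$. By~\eqref{eqQ}, we have $Qx\in B^n$ if and only if each $t\mapsto x(v'_g-tv_g,v_g)$ has degree less than $p-n$. It follows that $x\mapsto x^\vee$ carries $N_\nu$ to $N_{p-\nu}$ and $Y_l$ to $Y_{p-1-l}$, with
\[
\beta=-(-1)^l\alpha^\vee,\qquad\beta^\vee=-(-1)^{c+l}\alpha.
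\]
Apply (1) to the pair $(p-1-l,p-1-j)$, and use $\binom{p-j}{p-1-l}\equiv(-1)^{c+1}\binom l{j-1}$ modulo $p$.
\end{proof}

\begin{lemma}\label{LEMfactors}
The $\tau_{j,l}$ with $j<l$ are pairwise non-isomorphic.
\begin{enumerate}
\item The factors of $N_\nu$ and of $C_\nu$ are the $\tau_{j,l}$ with $j<\nu\leqslant l$. Each occurs once, and no two have the same type.
\item If $j<l$, then the image of $B^{M+j}/B^{M+j+1}$ in $C_{j+1}$ and the image of $A_{M+l+1}/A_{M+l}$ in $C_l$ are both isomorphic to $\tau_{j,l}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence is clear from lemma~\ref{LEMxR}(4).

(1) The linkage classes in $[0,p)$ are $\{0,c,p-1\}$ and the remaining pairs. The space $N_\nu$ embeds in both $A_\nu$ and $B^\nu/B^p$. So the class of a type that occurs in $N_\nu$ meets both $[0,\nu)$ and $[\nu,p)$. Such a class contains a unique pair with $j<\nu\leqslant l$, and $\tau_{j,l}\subset N_\nu$.

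Suppose that $j$ is the only member of the class in $[0,\nu)$. Then lemma~\ref{LEMrel}(1) applies. Up to factors of other types, $N_\nu$ agrees with $N_\nu\cap A_{j+1}\subset Y_j$, and this agrees with its image under $\alpha$. As $\beta$ vanishes on it, that image lies in $\ker\cF$, which has the dimension of $\tau_{j,l}$. So there is no other factor of this type. The only remaining case is $(j,l)=(c,p-1)$, and $x\mapsto x^\vee$ reduces it to the case $(0,p-1-c)$.

(2) By~\eqref{eqExact}, the cokernels of the two maps are quotients of $C_j$ and $C_{l+1}$ respectively. These do not have $\tau_{j,l}$ as a factor. So $\tau_{j,l}$ is a factor of each image, and by (1) it is the only one.
\end{proof}

\section{Subquotients of $\ov\Theta$}

From now on $m,r,j,l$ are as in subsection~\ref{subMain}. Put
\[
N=M+\lfloor r\rfloor+1,\qquad u=aT^{-s(N-1)}=(-1)^mb\,T^{-\lfloor r\rfloor}.
\]
Then $s(n)\leqslant v_T(a)$ if and only if $n<N$. Let $H_1$ and $H_0$ be the kernel and cokernel of $d:X_1/\varpi\to X_0/\varpi$.

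\begin{lemma}\label{LEMcomplex}
The representations $H_1$ and $H_0$ are the kernel and cokernel of
\[
Q-\mathbf a:\ind A_N\to\ind(\ov\cT/B^N),\qquad\text{where }\mathbf a[h,f_n]=\ov{aT^{-s(n)}}\,[h,e_n].
\]
\end{lemma}

\begin{proof}
We have $L_0\cap a^{-1}L=\prod_{n<N}\OO f_n\times\prod_{n\geqslant N}\OO a^{-1}e_n$. Modulo $\varpi$, the second product is the kernel of the map to $L_0/\varpi$. Its induction is therefore a subrepresentation of $X_1/\varpi$ killed by $\bU$, and $d$ maps it isomorphically to $\ind B^N$. Now pass to the quotients.
\end{proof}

Fix a type. Call a representation of $G$ \emph{negligible} if it has no factor of that type. Let $\mathcal N$ be the largest negligible subrepresentation of $H_0$.

\begin{lemma}\label{LEMbock}
Let $W\subset H_1$ be a subrepresentation such that $H_1/W$ is negligible, and let $0\neq\hbar\in\varpi\OO$. Suppose that $W$ is generated by elements $x$ which have a lift $\tilde x\in X_1$ with $d\tilde x\in\hbar X_0$. Then $x\mapsto d\tilde x/\hbar$ defines a $G$-equivariant map $\partial:W\to H_0/\mathcal N$. If $\partial$ is injective, then $\ov\Theta$ and the cokernel of $\partial$ have the same factors of the fixed type, with multiplicities.
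\end{lemma}

\begin{proof}
Consider the $x\in X_1$ with $dx\in\varpi^iX_0$. Let $J_i\subset X_1/\varpi$ be the set of their reductions, and let $D_i\subset X_0/\varpi$ be the set of reductions of the $dx/\varpi^i$. The $J_i$ decrease and the $D_i$ increase. We have $J_1=H_1$, $H_0=(X_0/\varpi)/D_0$, and $\ov\Theta=(X_0/\varpi)/\bigcup D_i$. For $i\geqslant1$, the map $x\mapsto dx/\varpi^i$ induces an isomorphism $J_i/J_{i+1}\cong D_i/D_{i-1}$.

We may take $\hbar=\varpi^n$. Then $W\subset J_n$, so $J_1/J_n$ is negligible, and hence so is $D_{n-1}/D_0$. Thus $\partial$ is well defined. If it is injective, then $W\cap J_{n+1}=0$. So $J_{n+1}$ is negligible, and hence so is $(\bigcup D_i)/D_n$. The cokernel of $W\to D_n/D_{n-1}$ is negligible as well, and the claim follows.
\end{proof}

\begin{lemma}\label{LEMinj}
Let $e$ be the standard generator of $\cI_n$. Let $\lambda_1\neq0$ and $\gamma$ be scalars, with $\gamma=0$ unless $\chi_n=\chi_{c-n}$. Then the endomorphism $e\mapsto(U-\gamma g_\infty\Pi-\lambda_1)e$ of $\cI_n$ is injective.
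\end{lemma}

\begin{proof}
The space $\cI_n$ is a sum of lines indexed by the oriented edges of the tree. The first term sends an edge to its $p$ continuations without backtracking, and the second term reverses it. Suppose that $x\neq0$ is in the kernel. In the convex hull of its support, take an edge that points to a leaf. The coefficients of the image at the continuations of this edge show that $x$ vanishes on it. The coefficient at the reversed edge then shows that $x$ vanishes there too, a contradiction.
\end{proof}

\section{Proof of theorem~\ref{MAIN}}

Theorem~\ref{REFORM} is the union of the following three propositions. It implies theorems~\ref{TRI} and~\ref{MAIN}, and the latter needs only the first two.

\begin{proposition}\label{PROP1}
Theorem~\ref{REFORM} holds if $v_p(T)\leqslant\frac12$ and $r\in\ZZ$.
\end{proposition}

\begin{proposition}\label{PROP2}
Theorem~\ref{REFORM} holds if $v_p(T)\leqslant\frac12$ and $r\notin\ZZ$.
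\end{proposition}

\begin{proposition}\label{PROP3}
Theorem~\ref{REFORM} holds if $\frac12<v_p(T)<1$.
\end{proposition}

\section{Proof of proposition~\ref{PROP1}}

We fix the type $r$. Let $e=[1,e_{M+r}]\in\cI_r$, and consider the map $\ind Y_r\to\cI_r$ given on $Y_r$ by
\begin{equation}\label{eqInt}
x\mapsto\sum_{g\in\sG}\big(\beta(v_g)\,g\Pi-r!\,\ov u\,\alpha(v_g)\,g\big)e.
\end{equation}
Suppose first that $r\geqslant1$. Then~\eqref{eqInt} is a subcomplex of the complex in lemma~\ref{LEMcomplex}. The quotient complex is induced from the injection $A_N/Y_r\to\ov\cT/B^{N-1}$. So $H_1$ is the kernel of~\eqref{eqInt}, and $H_0$ contains its cokernel.

The kernel of $(\alpha,\beta)$ on $Y_r$ is $N_r\cap N_{r+1}$. By lemma~\ref{LEMfactors}, its factors are of the form $\tau_{j',l'}$ with $j'<r<l'$, so its induction is negligible. By lemma~\ref{LEMbock} with $W=0$, it now suffices to prove two things. The first is that~\eqref{eqInt} is injective modulo $\ind(N_r\cap N_{r+1})$. The second is that its cokernel has a non-zero map to $\pi(l-j,\lambda,\omega^{j+m})$.

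\smallskip
\emph{Case 1: $r=j\geqslant1$.} Here $l\leqslant p-2$. By lemma~\ref{LEMrel}(1), the map~\eqref{eqInt} factors through $\alpha$ and gives an endomorphism of $\cI_j$. To compute it, take $\alpha$ supported at $g_\infty$. We have $(v_{g_\infty}\wedge v_{g_t})^{l-j}=(-1)^c$ and $g_\infty e=(-1)^{c+j+m}e$. So, up to a non-zero scalar, the endomorphism is
\[
e\mapsto\big(U-[j=l]\,j\,g_\infty\Pi-\lambda_1\big)e,\qquad\lambda_1=(-1)^{j+m}j!\tbinom{l+1}j\ov u\neq0.
\]
It is injective by lemma~\ref{LEMinj}. Let $\xi$ be the highest weight vector of $\sigma_{l-j}(j+m)$, viewed in $\pi(l-j,\lambda,\omega^{j+m})$. If $j<l$, then $\lambda=\lambda_1$, and $e\mapsto\xi$ is the required map.

If $j=l$, then $\lambda=\lambda_1-j(j+1)/\lambda_1$. Put $\xi^*=g_\infty\Pi\xi$. We have $U\xi=\lambda\xi-\xi^*$, $U\xi^*=0$, and $g_\infty\Pi\xi^*=\xi$. Hence $\xi-(j+1)\lambda_1^{-1}\xi^*$ is killed by $U-jg_\infty\Pi-\lambda_1$, and we send $e$ to it. It is non-zero, since no non-zero element of the image of $\bT-\lambda$ is supported on two adjacent vertices.

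\smallskip
\emph{Case 2: $r=l>j\geqslant1$.} The vector $e^*=\Pi e$ identifies $\cI_l$ with $\cI_j$. By lemma~\ref{LEMrel}(2), the map~\eqref{eqInt} factors through $\beta$ and gives an endomorphism of $\cI_j$. Taking $\beta$ supported at $g_\infty$, we find that it sends $g_\infty e^*$ to
\[
(-1)^{l+m}e^*+(-1)^c\,l!\,\ov u\,\tbinom l{j-1}^{-1}Ue^*.
\]
This is a non-zero multiple of $(U-\lambda)e^*$, and we conclude as in case~1.

\smallskip
\emph{Case 3: $r=c$.} Here $(j,l)=(0,c)$ and $\lambda=0$. The factors of $\ind_I^K\chi_c$ are $\tau_{0,c}$ and $\tau_{c,p-1}$. By~\eqref{eqExact} and lemma~\ref{LEMfactors}(2), we have $\alpha(Y_c)\cong\tau_{c,p-1}$ and $\beta(Y_c)\cong\tau_{0,c}$. As these are irreducible and distinct, the image of $(\alpha,\beta)$ is their direct sum. Under~\eqref{eqInt}, the summand $\ind\alpha(Y_c)$ embeds in $\cI_c$ with cokernel $\ind\tau_{0,c}$. The summand $\ind\beta(Y_c)$ maps to this cokernel by $\beta\mapsto\sum_g\beta(v_g)g\Pi\ov e$, where $\ov e\in\tau_{0,c}$ is non-zero. This is a non-zero multiple of $\bT$. So it is injective, and its cokernel is $\pi(p-1-c,0,\omega^{c+m})\cong\pi(c,0,\omega^m)$.

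\smallskip
\emph{Case 4: $r=0$.} Here $m\geqslant1$ and $(j,l)=(0,c)$, and $\mathbf a$ is non-zero on both $f_{M-1}$ and $f_M$. By~\eqref{eqStray}, the complex of lemma~\ref{LEMcomplex} has a subcomplex $\ind A_M\to\ind QA_M$, and the quotient is~\eqref{eqInt}. The computation of case~1 shows that the quotient is injective and that its cokernel maps onto $\pi(c,\lambda,\omega^m)$. So $H_0$ maps onto $\pi(c,\lambda,\omega^m)$, and $H_1\subset\ind A_M$.

It follows that $H_1$ lies in the kernel of the map~\eqref{eqInt} formed with $(m-1,p-1)$ in place of $(m,r)$. All factors of its source have type $-1$, so $H_1$ is negligible unless $-1$ is linked to $0$. If they are linked, then $\kappa-2(m-1)\equiv1$, and $(1,p-1)$ is a pair for $m-1$. The computation of case~2 then shows that $H_1=0$. Either way, lemma~\ref{LEMbock} applies with $W=0$.\qed

\section{Proof of proposition~\ref{PROP2}}\label{secProp2}

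Put $\nu=\lceil r\rceil$ and $u'=T/u$. Then $N=M+\nu$, and both $u$ and $u'$ lie in $\varpi\OO$. We have $j<\nu\leqslant l$, and at least one of the equalities $j=\nu-1$ and $l=\nu$ holds. Since $\mathbf a=0$, lemma~\ref{LEMcomplex} gives $H_1=\ind N_\nu$ and $H_0=\ind C_\nu$. We fix the type $j$, and put $\tau=\tau_{j,l}$ and $W=\ind\tau\subset H_1$. By lemma~\ref{LEMfactors}, the quotient $H_1/W$ is negligible. Let $\xi$ and $\xi'$ be the classes in $C_\nu$ of $[\Pi,e_{N-1}]$ and $Q[1,f_N]$.

We lift elements of $\ov\cS$ and $\ov\cT$ by taking Teichm\"uller lifts of their coefficients, and we keep the same letters. We write $\bigO(\hbar)$ for an element of $\hbar X_0$. For $y\in A_N$ and $z\in B^N$, the element $y+a^{-1}z$ lies in $X_1$, and
\begin{equation}\label{eqD}
d(y+a^{-1}z)=(\bU y-z)-u\,y^++u'\,\bU z^-+\bigO(\varpi T).
\end{equation}
Here $y^+$ consists of the terms of $y$ with $s(n)=s(N-1)$, with $f_n$ replaced by $e_n$. Likewise $z^-$ consists of the terms of $z$ with $s(n)=s(N)$, with $e_n$ replaced by $f_n$. Thus $y^+$ involves the index $N-1$, and also $M-1$ if $\nu=1$ and $m\geqslant1$. The element $z^-$ involves the index $N$, and also $N+1$ if $\nu=p-1$.

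Let $x=x_R\in\tau$ and $\rho_g=R(v_g,v_g)$. Then $\tilde x=x+a^{-1}Qx$ is a lift of $x\in H_1$, and $\bU x-Qx\in T\cT$. By~\eqref{eqD} and lemma~\ref{LEMxR}(1),(3),
\begin{equation}\label{eqLift}
\begin{split}
d\tilde x=(\bU x-Qx)&-\sum_g\rho_g\,g\Pi\Big([j=\nu-1]\,j!\,u\,[\Pi,e_{N-1}]+[l=\nu]\,u'\,\bU[1,f_N]\Big)\\
&-u\sum_g\gamma_g\,g\Pi\,[\Pi,e_{M-1}]+\bigO(\varpi T).
\end{split}
\end{equation}
The scalars $\gamma_g$ are zero unless $\nu=1$ and $m\geqslant1$. By~\eqref{eqStray}, the element $[\Pi,e_{M-1}]$ then vanishes in $H_0$.

\subsection{Completing the proof for $l>j+1$}\label{subGeneric}
Exactly one of the two brackets in~\eqref{eqLift} is non-zero. Take $\hbar=u$ if $j=\nu-1$, and $\hbar=u'$ if $l=\nu$. The map of lemma~\ref{LEMbock} is then, respectively,
\[
\partial x=-j!\sum_g\rho_g\,g\Pi\xi\qquad\text{or}\qquad\partial x=-\sum_g\rho_g\,g\Pi\xi'.
\]
By lemma~\ref{LEMfactors}(2), the relevant vector $\xi$ or $\xi'$ generates a copy of $\tau$ in $C_\nu$. The induction of this copy embeds in $H_0/\mathcal N$. So $\partial$ is a non-zero multiple of $\bT:\ind\tau\to\ind\tau$, and it is injective. By lemma~\ref{LEMbock}, the representation $\ind\tau/\bT\cong\pi(l-j,0,\omega^{j+m})$ is a factor of $\ov\Theta$. As $\lambda=0$, this is what we want.

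\subsection{Completing the proof for $l=j+1$}
Now both brackets equal $1$, and $\tau\cong\sigma_{p-2}(l+m)$. Apply lemma~\ref{LEMxR} with $j$ and $l$ interchanged, to a polynomial $R'$ of bidegree $(p-l,l)$ with $R'(v,v)=v_2^p-v_1^{p-1}v_2$. This form equals $1$ at $v_{g_\infty}$. At each $v_{g_t}$ it vanishes, and there $R'_1+R'_2=-1$. Hence
\[
x_{R'}=l!\,[g_\infty,f_N]+y,\qquad Qx_{R'}=-[g_\infty\Pi,e_{N-1}]+z,
\]
with $y\in A_N$ and $z\in B^N$. At $g_t$, the coefficient of $f_{N-1}$ in $y$ is $j!R'_2$, and the coefficient of $e_N$ in $z$ is $R'_1$. If $\nu=p-1$, the coefficient of $e_{N+1}$ there is zero. The displayed equations also show that
\begin{equation}\label{eqXi}
\xi'=-\xi/l!.
\end{equation}

Let $\Psi=g_\infty(y+a^{-1}z)$. If $\nu=1$ and $m\geqslant1$, let also $\Psi'=y'-a^{-1}z'$, with $y'$ and $z'$ as in~\eqref{eqStray}. By~\eqref{eqD},
\begin{align*}
d\Psi&=-[\Pi,e_{N-1}]-l!\,\bU[1,f_N]+\cE+\bigO(T),&\cE&=g_\infty(-uy^++u'\bU z^-),\\
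d\Psi'&=[\Pi,e_{M-1}]+\cE'+\bigO(T),&\cE'&=-uy'^+-u'\bU z'^-.
\end{align*}
We replace $\tilde x$ with the lift $\hat x=\tilde x-\sum_gg\Pi\big(\frac{u'}{l!}\rho_g\Psi-u\gamma_g\Psi'\big)$. Put
\[
\Delta=j!\,u-u'/l!=(-1)^{l+m}\,T\phi/l.
\]
Then~\eqref{eqLift} becomes
\begin{equation}\label{eqHat}
d\hat x=(\bU x-Qx)-\sum_gg\Pi\Big(\rho_g\Delta[\Pi,e_{N-1}]+\rho_g\tfrac{u'}{l!}\cE-u\gamma_g\cE'\Big)+\bigO(\varpi T).
\end{equation}

Suppose that $v_T(\phi)<0$, that is, $v_T(\Delta)<1$. Either $v_T(u)=v_T(u')=\frac12$, or $v_T(\Delta)$ is the smaller of these two valuations. In both cases $u^2$, $u'^2$, and $T$ lie in $\varpi\Delta\OO$. So $\hbar=\Delta$ gives $\partial x=-\sum_g\rho_gg\Pi\xi$, and we conclude as in subsection~\ref{subGeneric}.

Suppose that $v_T(\phi)\geqslant0$. Then $v_T(u)=v_T(u')=\frac12$, and $u'^2/T\equiv j!\,l!$ modulo $\varpi$. We take $\hbar=T$, and we first compute $\partial x$ modulo the image of $\cT$, that is, modulo the copy of $C_\nu$ at the base vertex. The term $\bU x-Qx$ lies in $T\cT$. Since $\Pi^2$ acts trivially, the $g_\infty$-components of $y$, $z$, and $z'$ also contribute only at the base vertex. The element $y'^+$ involves only the index $M-1$, so it vanishes in $H_0$. By~\eqref{eqXi}, the $g_t$-components of $y$ and $z$ contribute to $u'\cE/(l!\,T)$ the class
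\[
g_\infty\sum_tg_t\Pi\Big(-\frac{j!R_2'}{l!}\xi+j!R_1'\xi'\Big)=\frac1l\,g_\infty U\xi=\frac{(-1)^{j+m}}l\,\bT\xi.
\]
Here we use that $\xi$ is an eigenvector for $I$, that $g_\infty\xi=(-1)^{j+m}\xi$, and that $\dim\tau>1$. So, away from the base vertex, equation~\eqref{eqHat} gives
\[
\partial x=\frac{(-1)^{l+m}}l\,(\bT-\ov\phi)\sum_g\rho_g\,g\Pi\xi.
\]
The right side is a non-zero multiple of $(\bT^2-\ov\phi\,\bT)x$. Its difference with $\partial x$ is a $K$-equivariant map from $\tau$ to a quotient of $C_\nu$. This map is a scalar, because $\tau$ occurs only once in $C_\nu$. Therefore $\partial$ is a non-zero multiple of $(\bT-\lambda_1)(\bT-\lambda_2)$, where $\lambda_1+\lambda_2=\ov\phi$.

By lemma~\ref{LEMbock}, the semi-simplification of $\ov\Theta$ contains
\[
\pi(p-2,\lambda_1,\omega^{l+m})\oplus\pi(p-2,\lambda_2,\omega^{l+m}).
\]
Theorem~\ref{BERGER} allows this only if $\lambda_1\lambda_2=1$. Hence $\lambda_1+\lambda_1^{-1}=\ov\phi$, as required.\qed

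\section{Proof of proposition~\ref{PROP3}}\label{secAnnulus}

Put $q=p/T$. By~\eqref{eqHalo}, the matrices of $K$ and $\bU$ on $\cS$ and $\cT$ have entries in $\ZZ_p[[T]][q]$, and the quotient of this ring by $T$ is $\FF_p[q]$. So the objects of section~\ref{secNot} are the fibers at $q=0$ of objects over $\FF_p[[q]]$. These describe $\cS/T$, $\cT/T$, and $\bU$ for every $\delta$ with $0<v_p(T)<1$. In particular, nothing changes modulo $\varpi$, and the proof of proposition~\ref{PROP1} applies as it stands.

Each $A_i$ is still stable under $K$ over $\FF_p[[q]]$. By~\eqref{eqHalo} and lemma~\ref{LEMperiod}, we only have to check that the constant term of $P_{i,i-1}(h)$ is divisible by $p^2$ when $p\mid i$ and $h\in I$. For $T=0$, the function $(i-1)!\,h*\binom z{i-1}$ is an integral power series which modulo $p$ is a polynomial of degree less than $i$. The $i$th Mahler coefficient of any power of $z$ is divisible by $i!$. So the constant term is divisible by $ip$.

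Let $\widetilde N_\nu$ and $\widetilde C_\nu$ be the analogues of $N_\nu$ and $C_\nu$ over $\FF_p[[q]]$. The module $\widetilde N_\nu$ is saturated in $A_{M+\nu}$, so $\widetilde N_\nu/q$ embeds in $N_\nu$.

\begin{lemma}\label{LEMrank}
We have $\widetilde N_\nu/q=N_\nu$.
\end{lemma}

\begin{proof}
Otherwise there is a pair with $j'<\nu\leqslant l'$ such that $\widetilde N_\nu[1/q]$ has no factor of type $j'$. The sequences~\eqref{eqExact} remain exact over $\FF_p((q))$, and no index strictly between $j'$ and $l'$ is linked to $j'$. So this type is absent from $\widetilde N_{\nu'}[1/q]$ whenever $j'<\nu'\leqslant l'$. Either $j'$ is the least member of its class in $[0,p)$, or $l'$ is the greatest. Let $n$ be that member. By lemma~\ref{LEMfactors}, the type is then absent from the generic fibers of $\widetilde N_n$ and $\widetilde N_{n+1}$, and so from those of $\widetilde C_n$ and $\widetilde C_{n+1}$.

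By~\eqref{eqExact}, the maps $\alpha$ and $\beta$ over $\FF_p((q))$ are now surjective with the same kernel. Thus $\ind_I^K\chi_n\cong\ind_I^K\chi_{c-n}$. These representations have different socles unless $\chi_n=\chi_{c-n}$. So $(j',l')=(0,p-1)$.

In that case $\tau_{0,p-1}$ is the only factor of $N_1$. Hence $\widetilde N_1=0$, and some power $q^i$ kills $\widetilde C_1$. Choose $\delta$ with the given $\kappa$ and with $v_p(T)>\frac12$ so close to $1$ that $v_T(q^i)<\frac12$. Choose $a$ with $v_T(a)=m(p-1)+\frac12$. Equation~\eqref{eqD} is valid for $y$ and $z$ with coefficients in $\OO$, and it gives $q^iX_0\subset dX_1+uX_0$. So $q^i\Theta\subset\varpi q^i\Theta$, and $\ov\Theta=0$. This contradicts theorem~\ref{BERGER}.
\end{proof}

Now let $r\notin\ZZ$, and use the notation of section~\ref{secProp2}. By lemma~\ref{LEMrank}, each $x\in\tau$ lifts to some $x'\in\widetilde N_\nu$. All pairs with $j'<\nu\leqslant l'$ have sum $c^*$, so they satisfy $j'\leqslant j$ and $l'\geqslant l$. If $l>\nu$, then $N_\nu$ has no factor of type $\nu$, so $Qx'\in B^{N+1}$. If $j<\nu-1$, then it has no factor of type $\nu-1$, so $x'\in A_{N-1}$.

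Specialize $x'$ and $Qx'$ to $\OO/T$, lift their coefficients to $\OO$ (lifting zero to zero), and apply~\eqref{eqD}. We get
\[
d(x'+a^{-1}Qx')=-u\,x'^++u'\,\bU(Qx')^-+\bigO(T),
\]
where $x'$ and $Qx'$ are congruent to $x$ and $Qx$ modulo $\varpi$. If $l>j+1$, then one of the two terms vanishes, and we obtain the same map $\partial$ as in subsection~\ref{subGeneric}. If $l=j+1$, then the hypothesis $v_T(\phi)\leqslant-\frac12$ says that $\Delta$ divides both $u$ and $u'$. Taking $\hbar=\Delta$ and using~\eqref{eqXi}, we obtain $\partial x=-\sum_g\rho_gg\Pi\xi$. In both cases we conclude as in subsection~\ref{subGeneric}.\qed

\end{document}
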